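# Numerical homogenization without the logarithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** Known spaces that approximate elliptic problems with general $L^\infty$ coefficients to optimal order pay a power of $\log(1/H)$, either in the supports of the basis functions or in their number. We remove this factor. For every symmetric uniformly elliptic coefficient there is a space of optimal order whose basis functions live on ordinary vertex patches and whose stiffness matrix has $O(H^{-d})$ nonzero entries. The number of basis functions per vertex is bounded on average and never exceeds $C\log\log(1/H)$. It can be bounded uniformly in dimension two. In dimensions three and higher we prove that, in general, it cannot.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded Lipschitz domain. Let $\mathcal A_\Lambda$ be the class of measurable symmetric matrix fields with $I\le A\le\Lambda I$. Write $L=-\operatorname{div}A\nabla$, and let $u_f\in H^1_0(\Omega)$ solve $Lu_f=f$. For a subspace $V\subset H^1_0(\Omega)$ put
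$$\mathcal E(A,V)=\sup_{\|f\|_{L^2}=1}\ \inf_{v\in V}\|\nabla(u_f-v)\|_{L^2(\Omega)}.$$
By Céa's lemma this is, up to constants, the worst-case Galerkin error. If $\dim V=O(H^{-d})$, Weyl's eigenvalue bound shows that $\mathcal E=O(H)$ is the best possible order. We ask whether this order can be reached with the sparsity of classical finite elements.

### Previous results

For general coefficients there are two kinds of construction.

*Growing supports.* Localized orthogonal decomposition [MP] and gamblets [O] use $O(1)$ functions per vertex, with supports of radius $H\log(1/H)$. Super-localization [HP] aims at radius $H\log^{(d-1)/d}(1/H)$. Its local decay estimate was recently proved by Hauck, Ma and Peterseim [HMP]. The global estimate in [HP] also assumes stability of the basis.

*Growing local dimension.* With supports of radius $O(H)$, Grasedyck, Greff and Sauter [GGS] need $\log^{d+1}(1/H)$ functions per vertex; see also Babuška and Lipton [BL]. Ma [Ma] lowered the exponent to $d$. The best known exponent is $d-1$. It comes from the bound $\exp(-cn^{1/(d-1)})$ for the $n$-widths of $A$-harmonic functions in [HMP], which credits a first proof to Jin. That width bound is sharp for the Laplacian, so this route cannot remove the logarithm.

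Bounded local dimension was known under structural assumptions, such as unidirectional coefficients [BCO] or a Cordes-type condition [OZ]. Ye [Y] proved that uniform convergence fails if the local dimension is bounded and each basis function is both supported in, and determined by the coefficient in, a patch of radius $O(H)$. That paper leaves open the *support-only problem*: do fixed supports and bounded local dimension suffice when the basis may depend on the whole coefficient?

### New results

Fix $\gamma\ge1$. A *partition of unity at scale $H$* consists of an $H/\gamma$-separated set $\mathcal N\subset\overline\Omega$ and Lipschitz functions $\lambda_z:\overline\Omega\to[0,1]$, $z\in\mathcal N$, with
$$\sum_z\lambda_z=1,\qquad \operatorname{supp}\lambda_z\subset\overline{B_H(z)},\qquad |\nabla\lambda_z|\le\gamma/H.$$
The hat functions of a quasi-uniform, shape-regular mesh are an example.

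**Theorem 1.** Fix an integer $m\ge0$ and $\theta\in(0,1)$. There are $C,c,H_0>0$, depending only on $\Omega,\Lambda,\gamma,m,\theta$, with the following property. For every $A\in\mathcal A_\Lambda$ and every partition of unity at scale $H\le H_0$, there are spaces $V_z\subset H_0^1(\Omega)$ of functions supported in $\operatorname{supp}\lambda_z$ such that, with $V=\sum_zV_z$ and $n_z=\dim V_z$:

- (a) $\inf_{v\in V}\|\nabla(u_f-v)\|_{L^2}\le CH^{s+1}\|f\|_{H^s(\Omega)}$ for $s=0,\dots,m$;
- (b) $\max_z n_z\le C\log\log(1/H)$;
- (c) $\sum_z e^{cn_z}\le CH^{-d}$;
- (d) if $d=2$, then $\max_z n_z\le C$;
- (e) $V_z$ depends on $A$ only through its values within distance $CH^{1-\theta}$ of $z$.

Select a basis of $V$ from bases of the $V_z$. By (c), $\dim V\le CH^{-d}$, and the number of nonzero stiffness entries is at most
$$\sum_{|z-z'|\le2H}n_zn_{z'}\le C\sum_zn_z^2\le CH^{-d}.$$

**Theorem 2.** Let $d\ge3$. There is $\Lambda_d$ with the following property. For every $n$ and all sufficiently small $H$, there is a scalar coefficient $A\in\mathcal A_{\Lambda_d}$ such that
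$$\mathcal E(A,V)\ge nH$$
for every subspace $V\subset H^1_0(\Omega)$ whose restriction to each ball of radius $H$ has dimension at most $n$. Moreover, a single matrix-valued $A\in\mathcal A_{\Lambda_d}$ has this property for all $n$, along a sequence $H=H_n\to0$.

Thus the support-only problem has a positive answer for $d=2$ at every contrast, and a negative answer for $d\ge3$ once the contrast exceeds a fixed constant. In every dimension the answer is positive if the local dimension is counted on average.

These are results on approximation and sparsity. We make no claim about conditioning or the cost of computing the basis. We do not determine the smallest contrast in Theorem 2, or whether the rate in (b) is sharp.

### The idea

We regard each vertex patch as a window of *every* larger ball around it. On a window of radius $h$, a fixed number of functions approximates solutions from a ball of radius $r$ to accuracy $(h/r)^K$. For large $K$ these errors can be summed over scales, so no single scale has to be resolved to accuracy $H$. The difficulty is to find one small space that serves all radii $r$ at once. Sections 2–4 do this. Section 5 glues the spaces by the partition of unity method [BM], and Section 6 proves Theorem 2.

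A similar geometry appears in Chen and Hou [CH1, CH2], who take data on a small *subsampled* window inside a larger cell. They track the ratio of the two lengths through Poincaré and Caccioppoli inequalities, and find that a smaller window can improve localization.

## 2. The window theorem

In Sections 2–4, $A\in\mathcal A_\Lambda$ is defined on $\mathbb R^d$. Given a centre $z$, write
$$B_r=B_r(z),\qquad \|v\|_r=|B_r|^{-1/2}\|v\|_{L^2(B_r)},$$
and let $\operatorname{dist}_r$ be the distance in this norm. Note that $\|v\|_{tr}\le t^{-d/2}\|v\|_r$ for $t\le1$. Caccioppoli's inequality states that
$$\|\nabla u\|_{L^2(B_{3r/4})}\le C\big(r^{-1}\|u\|_{L^2(B_r)}+r\|Lu\|_{L^2(B_r)}\big).\tag{1}$$
Let $\mathcal H_r$ be the space of $v\in L^2(B_r)\cap H^1_{\rm loc}(B_r)$ that are $A$-harmonic, meaning $Lv=0$. It is a Hilbert space under $\|\cdot\|_r$.

**Theorem 3.** Let $K\ge1$ be an integer. There are $C_*,C,c>0$, depending only on $d,\Lambda,K$, with the following property. For $0<h\le1/16$ and every centre $z$ there is a space $W(z)\subset\mathcal H_h$ such that
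$$\operatorname{dist}_h(v,W(z))\le C_*(h/r)^K\|v\|_r\qquad\text{for all }h\le r\le1,\ v\in\mathcal H_r,\tag{2}$$
and:

- (i) $\dim W(z)\le C\log\log(1/h)$;
- (ii) if $\mathcal N$ lies in a bounded set $U$ and the balls $B_h(z)$, $z\in\mathcal N$, overlap at most $M_0$ times, then $\sum_{z\in\mathcal N}e^{c\dim W(z)}\le C_UM_0h^{-d}$, where $C_U$ depends only on $U,d,\Lambda,K$;
- (iii) if $d=2$, then $\dim W(z)\le C$.

It suffices to give a separate construction for each bound, and then take at each $z$ the space of smallest dimension.

Let $\sigma_1\ge\sigma_2\ge\cdots$ denote singular values. If $T$ is compact and $E$ is spanned by its first $n$ right singular vectors, then $\operatorname{dist}(Tv,TE)\le\sigma_{n+1}(T)\|v\|$.

**Lemma 4.** The restriction $\mathcal H_r\to\mathcal H_{r/2}$ satisfies $\sigma_k\le C_0k^{-1/d}$, with $C_0=C_0(d,\Lambda)$.

*Proof.* For small $\varepsilon$, cover $B_{r/2}$ by $n\le C\varepsilon^{-d}$ nonoverlapping cubes of side $\varepsilon r$ inside $B_{3r/4}$. If $v\in\mathcal H_r$ has mean zero on each cube, Poincaré's inequality and (1) give $\|v\|_{r/2}\le C\varepsilon\|v\|_r$. By the min–max principle, $\sigma_{n+1}\le C\varepsilon$. Also $\sigma_1\le2^{d/2}$. ∎

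**Proof of Theorem 3(i).** Horn's inequality [H] states that
$$\prod_{k\le n}\sigma_k(ST)\le\prod_{k\le n}\sigma_k(S)\sigma_k(T).$$
We use it as determinants are used in [LW, HMP]. The restriction $T_j:\mathcal H_{2^jh}\to\mathcal H_h$ is a product of $j$ operators from Lemma 4. Hence
$$\sigma_n(T_j)\le\big(C_0(n!)^{-1/(dn)}\big)^j\le2^{-(2K+d)j}$$
for a fixed $n=n(d,\Lambda,K)$.

Let $W$ be spanned by the first $n$ left singular vectors of the operators $T_j$ with $j\in\{1,2,4,8,\dots\}$ and $2^jh\le1$. Then $\dim W\le C\log\log(1/h)$. Every $r\in[2h,1]$ satisfies $2^jh\le r\le4^jh$ for one of these $j$, and then
$$\operatorname{dist}_h(v,W)\le2^{-(2K+d)j}\|v\|_{2^jh}\le4^{-Kj}\|v\|_r\le(h/r)^K\|v\|_r.$$
For $r<2h$, approximate $v$ by zero. ∎

## 3. Bounded dimension on average

We show that new functions are needed only near scales at which $A$ fails to behave like a constant matrix. We then show that such scales are rare for every coefficient.

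Put $k=2K$. For a constant matrix $\bar A\in\mathcal A_\Lambda$, let $\mathcal P(\bar A)$ be the space of $\bar A$-harmonic polynomials of degree less than $k$. Its dimension $D$ does not depend on $\bar A$.

Call $B_r$ *$\delta$-flat* if there is a constant $\bar A\in\mathcal A_\Lambda$ such that:

- (F1) for each $v\in\mathcal H_r$ there is an $\bar A$-harmonic $\bar v$ on $B_{r/2}$ with $\|v-\bar v\|_{r/2}\le\delta\|v\|_r$;
- (F2) for each $p\in\mathcal P(\bar A)$, the $A$-harmonic function $\hat p\in p+H^1_0(B_r)$ satisfies $\|\hat p-p\|_r\le\delta\|p\|_r$.

### 3.1 Flat scales

Given $\tau\in(0,1/4)$, call a subspace $E\subset\mathcal H_r$ *slow at $r$* if
$$\dim E=D\quad\text{and}\quad\|w\|_{\tau r}\ge\tau^{k-1/2}\|w\|_r\ \text{ for all }w\in E.$$
This definition does not involve $\bar A$, so $\bar A$ may change from one scale to the next. The following lemma is in the spirit of Avellaneda and Lin [AL].

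**Lemma 5.** There are $\tau\in(0,1/4)$ and $\delta>0$, depending only on $d,\Lambda,K$, such that the following hold whenever $B_r$ is $\delta$-flat.

1. There is a space that is slow at $r$.
2. If $E$ is slow at $r$, its restriction is slow at $\tau^2r$.
3. If $E$ is slow at $r$, then $\operatorname{dist}_{\tau^2r}(v,E)\le\tau^k\|v\|_r$ for all $v\in\mathcal H_r$.

*Proof.* Rescale to $r=1$ and set $\delta=\tau^{3k+3d/2}$. The constants $C,c$ below do not depend on $\tau$, which is chosen small in terms of them.

Take $\bar v$ in (F1) to be the $L^2(B_{1/2})$-projection of $v$ onto the $\bar A$-harmonic functions. Let $Pv\in\mathcal P(\bar A)$ be its Taylor polynomial of degree $k-1$ at $z$. The map $P$ is linear. Interior estimates for $\bar v$ give, for $\tau^3\le t\le\tau$,
$$\|Pv\|_t\le C\|v\|_1,\qquad\|v-Pv\|_t\le C(t^k+\delta t^{-d/2})\|v\|_1\le Ct^k\|v\|_1.\tag{3}$$
By equivalence of norms, polynomials of degree less than $k$ satisfy
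$$\|p\|_{t'}\ge c(t'/t)^{k-1}\|p\|_t\qquad(t'\le t).\tag{4}$$

*Part 1.* By (F2) and (4),
$$\|\hat p\|_\tau\ge(c\tau^{k-1}-\delta\tau^{-d/2})\|p\|_1\ge2\tau^{k-1/2}\|p\|_1\ge\tau^{k-1/2}\|\hat p\|_1.$$
So $\{\hat p:p\in\mathcal P(\bar A)\}$ has dimension $D$ and is slow.

*Part 2.* Let $w\in E$ and $p=Pw$. By (3) and slowness, $\|w-p\|_\tau\le C\tau^{1/2}\|w\|_\tau$. Hence
$$\|p\|_\tau\ge\tfrac12\|w\|_\tau\ge\tfrac12\tau^{k-1/2}\|w\|_1.\tag{5}$$
For $t\in\{\tau^2,\tau^3\}$, (4) and (5) give $\|p\|_t\ge ct^{k-1}\tau^{1/2}\|w\|_1$. By (3),
$$\|w-p\|_t\le Ct\tau^{-1/2}\|p\|_t\le\tfrac12\|p\|_t.$$
In particular, restriction to $B_{\tau^2}$ is injective on $E$. Moreover,
$$\|w\|_{\tau^3}\ge\tfrac12\|p\|_{\tau^3}\ge\tfrac c2\tau^{k-1}\|p\|_{\tau^2}\ge\tfrac c3\tau^{k-1}\|w\|_{\tau^2}\ge\tau^{k-1/2}\|w\|_{\tau^2}.$$

*Part 3.* By (5), $P:E\to\mathcal P(\bar A)$ is injective, hence bijective. Choose $w\in E$ with $Pw=Pv$. By (5) and (3), $\|w\|_1\le C\tau^{1/2-k}\|v\|_1$. Applying (3) to $v-w$ gives
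$$\|v-w\|_{\tau^2}\le C\tau^{2k}\|v-w\|_1\le C\tau^{k+1/2}\|v\|_1\le\tau^k\|v\|_1.\qquad∎$$

Fix these $\tau,\delta$. Put $\rho=\tau^2$ and $r_j=\rho^{-j}h$, and let $J$ be maximal with $r_J\le1$. Let $\nu(z)$ be the number of $j\in\{1,\dots,J\}$ for which $B_{r_j}(z)$ is not $\delta$-flat.

For $j=J,J-1,\dots,1$, choose $E_j\subset\mathcal H_{r_j}$ satisfying
$$\operatorname{dist}_{r_{j-1}}(v,E_j)\le\rho^K\|v\|_{r_j}\qquad(v\in\mathcal H_{r_j})\tag{6}$$
as follows.

- If $B_{r_j}$ is not flat, Lemma 4 provides such a space of dimension at most $C$.
- If $j<J$ and both $B_{r_j}$ and $B_{r_{j+1}}$ are flat, take the restriction of $E_{j+1}$.
- Otherwise, take any space that is slow at $r_j$.

By Lemma 5 and induction, $E_j$ is slow at every flat scale, so (6) holds there too.

Put $W(z)=\sum_jE_j|_{B_h}$. Iterating (6) gives (2) for $r=r_j$. Intermediate radii cost a constant factor. Each maximal run of flat scales contributes at most $D$ dimensions, and there are at most $\nu(z)+1$ runs. Therefore
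$$\dim W(z)\le C(1+\nu(z)).\tag{7}$$

### 3.2 Most scales are flat

We use the subadditive coarse-grained matrices of homogenization theory; see [AKM]. No periodicity or randomness is needed.

For a cube $Q$ and $e\in\mathbb R^d$, put $\ell_e(x)=e\cdot x$ and let $F_{Q,e}\in\ell_e+H^1_0(Q)$ be $A$-harmonic. Define
$$\mathbf a(Q)e=\frac1{|Q|}\int_QA\nabla F_{Q,e}.$$
Testing the equation with $F_{Q,e'}-\ell_{e'}$ gives
$$e'\cdot\mathbf a(Q)e=\frac1{|Q|}\int_QA\nabla F_{Q,e}\cdot\nabla F_{Q,e'}.$$
Thus $\mathbf a(Q)$ is symmetric. Jensen's inequality and energy minimality give $I\le\mathbf a(Q)\le\Lambda I$.

Split $Q$ into $2^{qd}$ equal subcubes $Q'$, and write $\operatorname{avg}$ for the average over them. With the Frobenius norm, set
$$\varepsilon_q(Q)=\operatorname{avg}|\mathbf a(Q')|^2-|\mathbf a(Q)|^2.$$
Let $G_e\in\ell_e+H^1_0(Q)$ equal $F_{Q',e}$ on each $Q'$, and put $\mathbf m=\operatorname{avg}\mathbf a(Q')-\mathbf a(Q)$. Energy orthogonality gives
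$$e\cdot\mathbf me=\frac1{|Q|}\int_QA\nabla(G_e-F_{Q,e})\cdot\nabla(G_e-F_{Q,e})\ge0.\tag{8}$$
Expanding the square and using $\mathbf a(Q)\ge I$, we obtain
$$\begin{aligned}\varepsilon_q(Q)&=\operatorname{avg}|\mathbf a(Q')-\mathbf a(Q)|^2+2\operatorname{tr}(\mathbf a(Q)\mathbf m)\\&\ge\operatorname{avg}|\mathbf a(Q')-\mathbf a(Q)|^2+2\operatorname{tr}\mathbf m\ \ge0.\end{aligned}\tag{9}$$

For a cube $Q_0$, let $S_i$ be the sum of $|Q||\mathbf a(Q)|^2$ over its dyadic subcubes of generation $i$. Then $0\le S_i\le d\Lambda^2|Q_0|$. Summing over all generations and telescoping gives
$$\sum_{Q\subset Q_0}\varepsilon_q(Q)|Q|=\sum_{i\ge0}(S_{i+q}-S_i)\le qd\Lambda^2|Q_0|.\tag{10}$$

**Lemma 6.** There is $q=q(d,\Lambda,K)$ with the following property. If $Q\supset B_r$ is a cube of side at most $12r$ and $\varepsilon_q(Q)\le1/q$, then $B_r$ is $\delta$-flat.

*Proof.* Otherwise there is a counterexample $(A_q,Q_q)$ for every $q$. Normalize the ball to $B_1(0)$, and pass to a subsequence with $\mathbf a(Q_q)\to\bar A$.

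Fix $e$, and write $F_q,G_q$ for the two functions in (8). Friedrichs' inequality on the subcubes gives $\|G_q-\ell_e\|_{L^2}\le C2^{-q}$. By (8) and (9), $\|F_q-G_q\|_{H^1}\le Cq^{-1/2}$. For $\varphi\in C_c^\infty(B_1)$, replacing $\varphi$ by its mean on each subcube and using (9) gives
$$\Big|\int\varphi\,\big(A_q\nabla G_q-\mathbf a(Q_q)e\big)\Big|\le C_\varphi(2^{-q}+q^{-1/2}).$$
Thus $F_q\to\ell_e$ strongly and $A_q\nabla F_q\rightharpoonup\bar Ae$ weakly in $L^2(B_1)$.

We now use Tartar's oscillating test functions [MT]. Suppose that $v_q$ is $A_q$-harmonic in $B_1$ and $v_q\rightharpoonup v$ in $H^1_{\rm loc}$. Along a subsequence, $A_q\nabla v_q\rightharpoonup\xi$ locally, with $\operatorname{div}\xi=0$. Test the equation for $v_q$ with $\varphi F_q$, test that for $F_q$ with $\varphi v_q$, and subtract. By symmetry and Rellich's theorem,
$$\begin{aligned}0=\int(F_qA_q\nabla v_q-v_qA_q\nabla F_q)\cdot\nabla\varphi\ &\longrightarrow\ \int(\ell_e\xi-v\bar Ae)\cdot\nabla\varphi\\&=\int\varphi\,e\cdot(\bar A\nabla v-\xi).\end{aligned}$$
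Hence $\xi=\bar A\nabla v$, and $v$ is $\bar A$-harmonic.

Suppose (F1) fails with this $\bar A$ for infinitely many $q$. Choose violating functions with $\|v_q\|_1=1$. By Caccioppoli's inequality and the previous paragraph, a subsequence converges in $L^2(B_{1/2})$ to an $\bar A$-harmonic function. This is a contradiction.

Suppose (F2) fails for infinitely many $q$. Choose violating polynomials with $\|p_q\|_1=1$. Along a subsequence, $p_q\to p$ and $\hat p_q\rightharpoonup v$ in $H^1(B_1)$. The limit $v$ is $\bar A$-harmonic and $v-p\in H^1_0(B_1)$, so $v=p$. Then $\|\hat p_q-p_q\|_1\to0$, again a contradiction.

So $B_1$ is flat for large $q$ in the subsequence, contrary to assumption. ∎

**Proof of Theorem 3(ii).** Fix $q$ from Lemma 6, and call $Q$ *bad* if $\varepsilon_q(Q)>1/q$. Let $\nu_{Q_0}(x)$ count the bad dyadic subcubes of $Q_0$, including $Q_0$ itself, that contain $x$. By (10), $\int\nu_{Q_0}\le M|Q_0|$ for an integer $M=M(d,\Lambda,K)$. Therefore
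$$|\{\nu_{Q_0}>2M\}|\le\tfrac12|Q_0|\qquad\text{for every cube }Q_0.$$

We apply the John–Nirenberg iteration. The set $\{\nu_{Q_0}>2Mi\}$ is the disjoint union of the bad cubes $Q$ that have exactly $2Mi$ bad strict ancestors in $Q_0$. On each such cube, $\nu_{Q_0}=2Mi+\nu_Q$. By induction, $|\{\nu_{Q_0}>2Mi\}|\le2^{-i}|Q_0|$. Hence
$$\int_{Q_0}e^{c\nu_{Q_0}}\le C|Q_0|.\tag{11}$$

Consider the $2^d$ shifted dyadic grids
$$\{2^{-i}([0,1)^d+n+(-1)^i\alpha):i\in\mathbb Z,\ n\in\mathbb Z^d\},\qquad\alpha\in\{0,\tfrac13\}^d.$$
Every ball of radius $r$ lies in a cube of side at most $12r$ from one of these grids. Indeed, take $2^{-i}\in(6r,12r]$ and choose the shift separately in each coordinate.

Let $\nu^*(x)$ count the bad cubes of side at most $16$, in all these grids, that contain $x$. By Lemma 6, each non-flat ball $B_{r_j}(z)$ lies in a bad cube of side between $2r_j$ and $12r_j$. These cubes are distinct for distinct $j$, since $\rho<1/16$. Thus $\nu(z)\le\nu^*(x)$ for all $x\in B_h(z)$.

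Let $U'$ be the $1$-neighbourhood of $U$. In each grid, cover $U'$ by finitely many cubes of side $16$. By (11) and Hölder's inequality over the grids, with a smaller $c$,
$$|B_h|\sum_{z\in\mathcal N}e^{c\nu(z)}\le M_0\int_{U'}e^{c\nu^*}\le C_UM_0.$$
Together with (7), this proves (ii). ∎

## 4. Bounded dimension in the plane

In the plane we recover a solution from a fixed number of point samples in the window. The interpolants are analogues of Bers' formal powers.

Identify $\mathbb R^2$ with $\mathbb C$. An $A$-harmonic function $v$ on a disc or on $\mathbb C$ has a stream function $\tilde v$, defined by $\nabla\tilde v=(A\nabla v)^\perp$, where $(\xi_1,\xi_2)^\perp=(-\xi_2,\xi_1)$. The function $\tilde v$ is $(A/\det A)$-harmonic.

Call $G=v+i\tilde v$ an *$A$-map*. The $A$-maps form a real vector space. They are $\Lambda$-quasiregular, because
$$|DG|^2=|\nabla v|^2+|A\nabla v|^2\le(\Lambda+\Lambda^{-1})A\nabla v\cdot\nabla v=(\Lambda+\Lambda^{-1})\det DG.$$
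We use three classical facts [Ah, AIM]. Let $U$ be $\mathbb C$ or the unit disc $\mathbb D$.

- *Stoilow factorization.* A nonconstant $\Lambda$-quasiregular map on $U$ equals $g\circ\chi$. Here $g$ is holomorphic on $U$, and $\chi$ is an orientation-preserving $\Lambda$-quasiconformal homeomorphism of $U$ fixing $0$. In particular, the argument principle holds, with positive multiplicities.
- *Mori's theorem.* If $U=\mathbb D$, then $|\chi(x)|\le16|x|^{1/\Lambda}$.
- *Quasisymmetry.* If $U=\mathbb C$ and $|x-a|\le M|y-a|$, then $|\chi(x)-\chi(a)|\le C(\Lambda,M)|\chi(y)-\chi(a)|$.

**Proof of Theorem 3(iii).** Take $z=0$. Since (2) involves only $B_1$, we may set $A=I$ outside $B_1$. Put $n=\lceil K\Lambda\rceil$.

*Step 1: the space.* Let $Q$ be a complex polynomial of degree at most $n$. By Lax–Milgram there is $\phi$, unique up to constants, with $\nabla\phi\in L^2(\mathbb R^2)$ and
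$$L\phi=\operatorname{div}\big((A-I)\nabla\operatorname{Re}Q\big).$$
Then $\operatorname{Re}Q+\phi$ is the real part of an $A$-map $F_Q$ on $\mathbb C$. Outside $\overline{B_1}$, the function $F_Q-Q$ is holomorphic with square-integrable derivative. Its Laurent series therefore has no positive powers. Fix the additive constants so that $F_Q-Q\to0$ at infinity. The map $Q\mapsto F_Q$ is real linear.

If $Q$ is constant, then $F_Q=Q$. Otherwise $F_Q=g\circ\chi$, where $g$ is entire and tends to infinity at infinity, hence is a polynomial. Winding numbers on a large circle give $\deg g=\deg Q$. Thus, for $Q\ne0$,
$$F_Q(x)=c\prod_{i=1}^{\deg Q}\big(\chi(x)-\chi(a_i)\big),\qquad c\ne0,\tag{12}$$
where $\chi$ may depend on $Q$. So $F_Q$ has at most $n$ zeros. By counting real dimensions, the maps $F_Q$ interpolate arbitrary complex data at any $n+1$ distinct points.

Put $W=\{\operatorname{Re}F_Q|_{B_h}\}$. Then $\dim W\le2n+2$.

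*Step 2: stability of interpolation.* Let $v\in\mathcal H_r$, and let $G=v+i\tilde v$, where $\tilde v$ has mean zero on $B_{3r/4}$. By (1), Poincaré's inequality and the De Giorgi–Moser local bound,
$$S:=\sup_{B_{r/2}}|G|\le C\|v\|_r.$$
Rescale so that $B_{r/2}$ becomes $\mathbb D$. The window then has radius $t=2h/r$. We may assume $16t^{1/\Lambda}\le1/2$, since otherwise (2) holds with the zero approximant.

Let $F=F_Q$ agree with $G$ at $n+1$ distinct points of the window. If $F=G$ on $\mathbb D$, we are done. Otherwise we claim that $\sup_{\mathbb D}|F|\le CS$. We may assume $F\ne0$.

Choose a circle $|y|=R\in(1/2,1)$ at distance at least $1/(4n+4)$ from all the zeros $a_i$ of $F$. For $x\in\mathbb D$ and $|y|=R$,
$$|x-a_i|\le|y-a_i|+2\le(8n+9)|y-a_i|.$$
By (12) and quasisymmetry, $\sup_{\mathbb D}|F|\le C\min_{|y|=R}|F(y)|$.

If this minimum exceeded $S$, then $F$ and $F-G$ would have the same winding number on the circle. But $F$ has at most $n$ zeros with multiplicity, while $F-G$ has at least $n+1$ inside the circle. So the minimum is at most $S$, which proves the claim.

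*Step 3: decay.* Factor $F-G=g_1\circ\chi_1$ on $\mathbb D$. Then $|g_1|\le CS$. By Mori's theorem, $\chi_1$ maps the window into the disc of radius $16t^{1/\Lambda}$, and $g_1$ has $n+1$ zeros there. Dividing by the corresponding Blaschke factors and using the maximum principle gives
$$|F-G|\le CS\,(43\,t^{1/\Lambda})^{n+1}\le Ct^KS\qquad\text{on the window}.$$
Taking real parts proves (2). ∎

## 5. Proof of Theorem 1

**Reflection at the boundary.** There are $R_0>0$ and finitely many sets $\Omega_i$, each either $\mathbb R^d$ or a rotated Lipschitz epigraph, such that every $z\in\overline\Omega$ has an index $i(z)$ with
$$\Omega\cap B_{R_0}(z)=\Omega_{i(z)}\cap B_{R_0}(z).$$
For an epigraph $\{x_d>\eta(x')\}$, put $\iota(x)=(x',2\eta(x')-x_d)$. This is a volume-preserving involution that fixes the boundary. Let $\Gamma\ge1$ bound the Lipschitz constants of these maps.

Put $A_i=A$ on $\Omega_i\cap\Omega$ and $A_i=I$ on $\Omega_i\setminus\Omega$. Extend it to $\mathbb R^d$ by $A_i\circ\iota=D\iota\,A_i\,D\iota^T$. Then $\Gamma^2A_i\in\mathcal A_{\Gamma^4\Lambda}$, so Theorem 3 applies to each $A_i$.

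For $z\in\overline{\Omega_i}$ we have $\iota(B_r(z)\setminus\Omega_i)\subset B_{\Gamma r}(z)$, because a segment from $z$ to a point outside $\Omega_i$ meets $\partial\Omega_i$. Suppose that $\Gamma r\le R_0$, that $Lu=g$ in $\Omega\cap B_{\Gamma r}(z)$, and that $u=0$ on $\partial\Omega$. Then the odd extensions of $u$ and $g$ satisfy the $A_{i(z)}$-equation in $B_r(z)$. To see this, test the original equation with $\varphi-\varphi\circ\iota$.

**The spaces.** Put $h=6\Gamma H$. In this section let $r_j=2^jh$. Choose $J$ with $2^J\le H^{-\theta}<2^{J+1}$ and put $R=r_J$. Take $H_0$ so small that $h\le1/16$ and $\Gamma R\le\min(R_0,1)$.

For $z\in\mathcal N$, let $W_z\subset\mathcal H_h$ be a space of least dimension that satisfies (2) for the coefficient $A_{i(z)}$ and the radii $h\le r\le R$. This requirement involves only $A|_{\Omega\cap B_{\Gamma R}(z)}$, and we select $W_z$ as a function of that restriction.

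For a function $w$ on $B_h(z)$, define $w^\sharp$ on $B_H(z)$ as follows. If $\overline{B_H(z)}$ meets $\partial\Omega$, then $\iota(B_H(z))\subset B_{h/2}(z)$, and we put $w^\sharp=(w-w\circ\iota)/2$. This function vanishes on $\partial\Omega$. Otherwise put $w^\sharp=w$.

For a polynomial $p$, let $\phi_p\in H^1_0(\Omega\cap B_{\Gamma R}(z))$ solve $L\phi_p=p$. Define
$$V_z=\{\lambda_z(w^\sharp+\phi_p):\ w\in W_z,\ \deg p<m\}\subset H^1_0(\Omega),$$
where $p=0$ if $m=0$. Part (e) holds by construction. Since $n_z\le\dim W_z+C$, parts (b), (c) and (d) follow from Theorem 3 for the finitely many $A_i$. It remains to prove (a).

**A subsampled Poincaré inequality.** Extend $f$ boundedly to $H^s(\mathbb R^d)$. Fix $z$, and let $p$ be the $L^2(B_h)$-projection of $f$ onto polynomials of degree less than $s$, with $p=0$ if $s=0$. For $r\ge h$,
$$\|f-p\|_{L^2(B_r)}\le Ch^s(r/h)^{2s+d/2}\|f\|_{H^s(B_r)}.\tag{13}$$
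This is a crude higher-order form of the inequality in [CH2]. It is trivial for $s=0$. For $s\ge1$, the Bramble–Hilbert lemma gives $p_r$ of degree less than $s$ with $\|f-p_r\|_{L^2(B_r)}\le Cr^s\|f\|_{H^s(B_r)}$. Since $p-p_r$ is the projection of $f-p_r$,
$$\|p-p_r\|_{L^2(B_r)}\le C(r/h)^{s+d/2}\|p-p_r\|_{L^2(B_h)}\le C(r/h)^{s+d/2}\|f-p_r\|_{L^2(B_h)}.$$
This proves (13). The same polynomial growth bound and the energy estimate give
$$\|\phi_p\|_{L^2}\le C2^{(s+d/2)J}\|f\|_{L^2(B_h)}.\tag{14}$$

**Summation over scales.** Let $u$ and $g$ be the odd extensions to $B_R$ of $u_f-\phi_p$ and $(f-p)|_\Omega$. Let $v_j\in u+H^1_0(B_{r_j})$ be $A_{i(z)}$-harmonic. The energy estimate gives $\|u-v_j\|_{r_j}\le Cr_j^2\|g\|_{r_j}$. On $B_h$,
$$u=(u-v_0)+\sum_{j<J}(v_j-v_{j+1})+v_J.$$
Here $v_j-v_{j+1}\in\mathcal H_{r_j}$, and its norm is at most $Cr_{j+1}^2\|g\|_{r_{j+1}}$. Apply (2) to these differences and to $v_J$. We obtain $w\in W_z$ with
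$$\|u-w\|_{L^2(B_h)}\le Ch^2\sum_{j=0}^J2^{(2-K)j}\|g\|_{L^2(B_{r_j})}+C2^{-KJ}\|u\|_{L^2(B_R)}.$$

Put $\psi_z=\lambda_z(w^\sharp+\phi_p)\in V_z$. Then $\lambda_zu_f-\psi_z=\lambda_z(u-w)^\sharp$. By (1), the error $e_z=\|\nabla(\lambda_zu_f-\psi_z)\|_{L^2}$ satisfies
$$e_z\le Ch\sum_{j=0}^J2^{(2-K)j}\|f-p\|_{L^2(B_{\Gamma r_j})}+Ch^{-1}2^{-KJ}\|u_f-\phi_p\|_{L^2(\Omega\cap B_{\Gamma R})}.$$

The balls $B_{\Gamma r_j}(z)$, $z\in\mathcal N$, overlap at most $C2^{jd}$ times. Using (13), (14), Minkowski's inequality and $\|u_f\|_{L^2}\le C\|f\|_{L^2}$, we get
$$\Big(\sum_ze_z^2\Big)^{1/2}\le C\Big(h^{s+1}\sum_{j\ge0}2^{(2+2s+d-K)j}+h^{-1}2^{(s+d-K)J}\Big)\|f\|_{H^s(\Omega)}.$$
Choose an integer $K\ge2m+d+3+(m+2)/\theta$. The right side is then at most $CH^{s+1}\|f\|_{H^s(\Omega)}$. The supports of the $\lambda_z$ have bounded overlap, so $v=\sum_z\psi_z$ satisfies (a). ∎

## 6. Proof of Theorem 2

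Near a conical point in $\mathbb R^3$, a solution can have energy norm much larger than $H$ on $B_H$. A space of optimal order must then resolve it there. We accumulate arbitrarily many independent solutions of this kind. At each step, a shell in the coefficient pushes the solutions already constructed into other angular modes, which makes room for a new one.

### 6.1 Changing modes on a cylinder

Let $\mathcal C=\mathbb R\times(\mathbb R/2\pi\mathbb Z)^2$, with coordinates $(t,y)$. All solutions on $\mathcal C$ will be even in each of $y_1$ and $y_2$.

Call a smooth symmetric $2\times2$ field $b(t,y)$ *admissible* if:

- $\frac1{10}I\le b\le I$, and $b=b_0:=\frac12I$ for large $|t|$;
- its diagonal entries are even, and its off-diagonal entries are odd, in each $y_i$.

The operator
$$\mathcal L_b=-\partial_t^2+\tfrac14-\operatorname{div}_y(b\nabla_y)$$
preserves evenness and is an isomorphism $H^1(\mathcal C)\to H^{-1}(\mathcal C)$. For $b=b_0$ it annihilates $e^{\pm\mu_kt}\cos ky_i$, where $\mu_k=(\frac14+\frac12k^2)^{1/2}$. It will be essential that $\mu_1=\sqrt3/2<1$.

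The next lemma is a finite version of the mode switching used in counterexamples to unique continuation by Pliś, Miller and Mandache [P, Mi, Man].

**Lemma 7.** For every $N\ge1$ there are $T>0$, an admissible $\beta$ equal to $b_0$ outside $\{-T<t<0\}$, and a smooth solution of $\mathcal L_\beta\psi=0$ such that:

- for $t\le-T$, $\psi$ is a nonzero multiple of $e^{-\mu_1t}\cos y_1$;
- for $t\ge0$, $\psi$ is a multiple of $e^{-\mu_Nt}\cos Ny_i$, for some $i\in\{1,2\}$.

*Proof.* Put $l=k+1$. It suffices to pass, on a finite interval of increasing $t$, from $e^{-\mu_kt}\cos ky_1$ to a nonzero multiple of $e^{-\mu_lt}\cos ly_2$, with $b=b_0$ near both ends. We then concatenate such passages, exchanging $y_1$ and $y_2$ each time. A passage has four stages.

First, change $b_{22}$ smoothly from $1/2$ to $k^2/(2l^2)\ge1/8$. This does not affect the solution. In the variables $X=ky_1$, $Y=ly_2$, the angular coefficient is now $\frac12k^2I$.

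Second, define
$$M_\alpha=\begin{pmatrix}\cos X\cos Y-2\alpha\sin^2Y&2\sin X\sin Y\\2\sin X\sin Y&0\end{pmatrix}.$$
In the variables $(X,Y)$,
$$-M_\alpha\nabla(\cos X+\alpha\cos Y)=(\sin X\cos X\cos Y,\ 2\sin^2X\sin Y),$$
and this field has divergence $\cos Y$. Consequently
$$\psi=e^{-\mu_kt}\big(\cos X+\alpha(t)\cos Y\big)$$
solves the equation with angular coefficient $\frac12k^2I+(\alpha''-2\mu_k\alpha')M_\alpha$. Let $\alpha$ pass smoothly from $0$ to $1$, slowly enough to preserve the bounds on $b$. The parity conditions hold by inspection.

Third, exchange $X$ and $Y$ in this construction, and lower the amplitude of $\cos X$ from $1$ to $0$.

Fourth, continue with $\psi=\exp(-\int^t\mu)\cos ly_2$ and
$$b=\operatorname{diag}\Big(\tfrac12,\ \frac{\mu^2-\mu'-1/4}{l^2}\Big),$$
where $\mu(t)$ passes slowly from $\mu_k$ to $\mu_l$. ∎

### 6.2 Solutions produced by arbitrarily small sources

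Let $\mathcal C_-=\{t<0\}$, and let $\mathcal X$ be the space of even solutions $v\in H^1(\mathcal C_-)$ of $\mathcal L_{b_0}v=0$. Each $v\in\mathcal X$ is an $H^1$-orthogonal sum of *modes* $e^{\mu t}\phi(y)$, where $\mu>0$ and $(\frac14-\frac12\Delta_y)\phi=\mu^2\phi$. Call a subspace *graded* if it is spanned by finitely many modes.

Call a subspace $E\subset\mathcal X$ with basis $v_1,\dots,v_n$ *free* if the following holds. For every $\varepsilon>0$ there are an admissible $b$, equal to $b_0$ on $\mathcal C_-$, and even functions $w_i\in H^1(\mathcal C)$ such that
$$\mathcal L_bw_i=0\text{ on }\mathcal C_-,\qquad\|e^{-t}\mathcal L_bw_i\|_{L^2(\mathcal C)}+\|w_i-v_i\|_{H^1(\mathcal C_-)}\le\varepsilon.\tag{15}$$
The definition does not depend on the basis. We record three consequences.

- (A) If bases of free spaces converge to a linearly independent family, that family spans a free space.
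- (B) If $E$ is free and $R\ge0$, then $\{v(\cdot-R)|_{\mathcal C_-}:v\in E\}$ is free. To see this, translate $b$ and the $w_i$ in $t$.
- (C) If $E$ is free and graded, then for any prescribed $R\ge0$ we may also require $b=b_0$ on $\{t\le R+1\}$ in (15). Indeed, translation by $R+1$ only multiplies each mode by a constant, and $\varepsilon$ can be chosen after $R$.

Fix a smooth function $\chi:\mathbb R\to[0,1]$ with $\chi=1$ for $t\le0$ and $\chi=0$ for $t\ge1$. Put $\chi_R=\chi(t-R)$.

**Lemma 8.** There are free graded spaces of every finite dimension.

*Proof.* The zero space is free. Let $E$ be free and graded, and extend its modes to all of $\mathcal C$. We construct a free graded space of dimension $\dim E+1$.

Choose $N$ larger than all frequencies occurring in $E$, and take $T,\beta,\psi$ from Lemma 7. Define a bounded operator $Z:H^1(\mathcal C_-)\to H^1(\mathcal C)$ by
$$Zw=\mathcal L_\beta^{-1}\operatorname{div}_y\big((\beta-b_0)\nabla_yw\big).$$
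For $v\in E$ we have $\mathcal L_\beta(v+Zv)=0$ on $\mathcal C$. Put
$$Sv=(v+Zv)(\cdot-T)|_{\mathcal C_-}\in\mathcal X.$$

*Step 1: $S$ is injective.* If $Sv=0$, then $v+Zv$ vanishes on an open set. Second-order elliptic equations with smooth real coefficients have the unique continuation property, so $v+Zv=0$ on $\mathcal C$. Thus $v\in H^1(\mathcal C)$. Since $v$ is a finite sum of growing modes, $v=0$.

*Step 2: $Sv$ has no $\cos y_1$ component.* Put $w=v+Zv$. By symmetry of $\beta$, the integral
$$\int(w\,\partial_t\psi-\psi\,\partial_tw)\,dy$$
does not depend on $t$. For $t>0$, the $\cos Ny_i$ coefficient of $w$ comes only from $Zv\in H^1$, so it is a multiple of $e^{-\mu_Nt}$. The integral therefore vanishes. For $t<-T$, the $\cos y_1$ coefficient of $w$ has the form $ae^{\mu_1t}$, and the integral is a nonzero multiple of $a$. Hence $a=0$.

*Step 3: $SE$ is free.* Take $b$ and $w_i$ as in (C), and put
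$$\tilde b=b+\beta-b_0,\qquad\tilde w_i=w_i+\chi_RZw_i.$$
The field $\tilde b$ is admissible, because the two perturbations of $b_0$ have disjoint supports. Moreover,
$$\mathcal L_{\tilde b}\tilde w_i=\mathcal L_bw_i-\chi_R''Zw_i-2\chi_R'\partial_tZw_i.$$
This vanishes on $\mathcal C_-$. For $\varepsilon\le1$ its weighted norm in (15) is at most $\varepsilon+Ce^{-R}$. Also $\|\tilde w_i-(v_i+Zv_i)\|_{H^1(\mathcal C_-)}\le C\varepsilon$. Here $C$ is independent of $R$ and $\varepsilon$. Translate by $T$, and take $R$ large and $\varepsilon$ small.

*Step 4: passing to leading modes.* By Gaussian elimination, $SE$ has a basis $v_i'$ whose lowest nonzero modes $e^{\kappa_it}\phi_i$ are linearly independent. As $R\to\infty$,
$$e^{\kappa_iR}v_i'(\cdot-R)\to e^{\kappa_it}\phi_i\qquad\text{in }H^1(\mathcal C_-).$$
By (A) and (B), these modes span a free graded space $E'$. By Steps 1 and 2, $\dim E'=\dim E$, and no element of $E'$ has a $\cos y_1$ component.

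*Step 5: adding a mode.* Apply (C) to $E'$, and adjoin the function $w=\chi_Re^{\mu_1t}\cos y_1$. It satisfies
$$\|e^{-t}\mathcal L_bw\|_{L^2}\le Ce^{(\mu_1-1)R},$$
which tends to $0$ as $R\to\infty$. Thus $E'\oplus\mathbb R\,e^{\mu_1t}\cos y_1$ is free and graded. ∎

### 6.3 Transfer to Euclidean space

Fix a bi-Lipschitz map $\Theta$ from $[0,\pi]^2$ onto the closed upper unit hemisphere. Put $\Phi(t,y)=e^t\Theta(y)$, as in the Zorich map. Then $D\Phi=e^tG(y)$, with $G$ and $G^{-1}$ bounded. Given an admissible $b$ and an even $w$, define on the upper half-space
$$A\circ\Phi=\frac{G\operatorname{diag}(1,b)\,G^T}{|\det G|},\qquad u\circ\Phi=e^{-t/2}w.$$
Extend $u$ evenly across $\{x_3=0\}$, and extend $A$ by the corresponding reflection of tensors. The ellipticity bounds of $A$ are absolute constants. A change of variables gives
$$(Lu)\circ\Phi=\frac{e^{-5t/2}\mathcal L_bw}{|\det G|},\qquad\|Lu\|_{L^2(\mathbb R^3)}\le C\|e^{-t}\mathcal L_bw\|_{L^2(\mathcal C)},$$
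and
$$\|\nabla u\|^2_{L^2(B_1)}\simeq\int_{\mathcal C_-}|\partial_tw-\tfrac12w|^2+|\nabla_yw|^2.$$
No source appears on $\{x_3=0\}$, because the parity conditions make the conormal flux vanish on the sides of the square. The origin is removable, because it has zero capacity.

The quadratic form $w\mapsto\|\nabla u\|^2_{L^2(B_1)}$ is continuous on even functions in $H^1(\mathcal C_-)$ and does not depend on $b$. It vanishes only on multiples of $e^{t/2}$. So a free space of dimension $n+2$ contains $n+1$ functions that are orthonormal for this form.

Apply (15) to these functions. Multiply the resulting $w_i$ by $\chi_R$, which adds at most $Ce^{-R}\|w_i\|_{H^1}$ to the weighted source norm, and take $R$ large. The Gram matrix tends to the identity as $\varepsilon\to0$, so we can orthonormalize at bounded cost. After multiplying $A$ by a constant, we obtain an absolute constant $\Lambda_0$ with the following property.

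> For every $n$ and $\varepsilon>0$, there are $A\in\mathcal A_{\Lambda_0}$ on $\mathbb R^3$ and compactly supported $u_0,\dots,u_n\in H^1(\mathbb R^3)$ such that $\|Lu_i\|_{L^2}\le\varepsilon$ and the $\nabla u_i$ are orthonormal in $L^2(B_1)$.

For $d=3$, call $B_1$ a *cell* and put $M=1$.

For $d>3$, use the coefficient $\operatorname{diag}(A,I)$ and the functions $u_i(x')\zeta(x''/\ell)$. Here $\zeta\in C_c^\infty(\mathbb R^{d-3})$ equals $1$ on $[0,1]^{d-3}$, and $\ell$ is a large integer. The cells are the $M=\ell^{d-3}$ products of $B_1$ with the unit cubes of $[0,\ell]^{d-3}$. The new sources have norm at most $CM^{1/2}(\varepsilon+\ell^{-2}\|u_i\|_{L^2})$.

In either case we have compactly supported functions, still called $u_i$, whose gradients are orthonormal on each of $M$ disjoint cells. Their sources $f_i=Lu_i$ satisfy $\|f_i\|_{L^2}\le C\varepsilon M^{1/2}$. Each cell lies in a ball of radius $d$.

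### 6.4 Conclusion

Suppose that $V$ has dimension at most $n$ on each cell. On a given cell, some combination $\sum c_i\nabla u_i$ with $\sum c_i^2=1$ is orthogonal to $\nabla V$. By Cauchy–Schwarz, the squared distances of the $\nabla u_i$ from $\nabla V$ on that cell sum to at least $1$. Summing over cells, we find an index $i$ with
$$\inf_{v\in V}\|\nabla(u_i-v)\|_{L^2}\ge\Big(\frac M{n+1}\Big)^{1/2}\ge\frac{c}{\varepsilon\sqrt{n+1}}\|f_i\|_{L^2}.$$

Dilate the construction by the factor $H/d$. This multiplies the ratio of error to source norm by $H/d$, and puts each cell in a ball of radius $H$. For all small $H$, a translate of the supports fits in any prescribed ball in $\Omega$. The $u_i$ are then exact Dirichlet solutions, whatever the coefficient is outside that ball. Taking $\varepsilon$ small in terms of $n$ and $d$ gives $\mathcal E(A,V)\ge nH$.

To obtain a single matrix-valued coefficient, place the constructions for $n=1,2,\dots$ in disjoint balls, at sufficiently small scales $H_n$. Put $A=I$ elsewhere.

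For scalar coefficients we use the theorem of Marino and Spagnolo [MS]. It states that for each $A\in\mathcal A_{\Lambda_0}$ there are scalar coefficients $a_j$, with $C_d^{-1}\le a_j\le C_d\Lambda_0$, whose Dirichlet solutions converge weakly in $H^1_0(\Omega)$ to those of $A$ for every source. The constant $C_d$ depends only on $d$.

Fix $n$ and $H$, and apply this to the sources $f_i$. By weak lower semicontinuity, for large $j$ the Gram matrix of the gradients on each of the finitely many cells is at least half the original one. The preceding argument therefore applies to $C_da_j$, with the loss of a constant factor that is absorbed in the choice of $\varepsilon$. Theorem 2 follows with $\Lambda_d=C_d^2\Lambda_0$. ∎
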